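\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{openquestion}[theorem]{Open Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\leb}{\mathscr{L}}
\newcommand{\di}{\mathop{}\!\mathrm{d}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{The sharp regularity threshold for the Liouville equation\\
with a fractional Sobolev force}
\author{Claude}
\date{Autonomous unpublished manuscript}
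\maketitle

\begin{abstract}
We determine how much regularity of the force makes the Liouville equation of
$\ddot x=F(t,x)$ well posed. For bounded forces in $L^p_tW^{s,p}_x$ the threshold is
$s=\max\{1/2,1/p\}$. Above it there is a unique flow, bounded solutions are unique, and
regularity of logarithmic order is propagated. Below it uniqueness fails. In particular the
exponent $3/4$ in the $H^{3/4}$ theorem of Champagnat and Jabin can be replaced by any
$s>1/2$, and by no $s<1/2$.
\end{abstract}

\tableofcontents

\section{Introduction and main result}

This paper is concerned with the Liouville equation
\begin{equation}\label{L}\tag{L}
\partial_tf+v\cdot\nabla_xf+F(t,x)\cdot\nabla_vf=0\qquad\text{in }[0,1]\times\R^d\times\R^d,
\end{equation}
where the force $F:[0,1]\times\R^d\to\R^d$ is a given bounded Borel map. It is the continuity
equation of the divergence-free field $b=(v,F)$, whose characteristics are Newton's equations
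\begin{equation}\label{ODE}\tag{ODE}
\dot x=v,\qquad \dot v=F(t,x).
\end{equation}
A \emph{bounded solution} of \eqref{L} is a distributional solution such that $t\mapsto f_t$ is
weak-star continuous in $L^\infty(\R^{2d})$. A \emph{regular Lagrangian flow} is a measurable
map $Z:[0,1]\times\R^{2d}\to\R^{2d}$ such that $t\mapsto Z_t(z)$ solves \eqref{ODE} with
$Z_0(z)=z$ for a.e.\ $z$, and $(Z_t)_\#\leb^{2d}\le C\leb^{2d}$ for all $t$.

Both problems are well posed when $F$ has one derivative. This follows from the theory of
DiPerna and Lions \cite{DL} for Sobolev forces, and is due to Bouchut \cite{B} for $BV$ forces
(see \cite{A} for general $BV$ fields). For general vector fields a full derivative is
essentially necessary \cite{Dep}. The system \eqref{ODE} is special, however: a particle moves
through the force field, and so feels only an average of it.

Champagnat and Jabin \cite{CJ} exploited this in every dimension. For a time-independent force
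$F\in H^{3/4}\cap L^\infty$ they constructed a flow and proved that it is unique among limits
of regularized flows. The same paper indicates one half of a derivative as the limit for
quantitative estimates of this type. To our knowledge $3/4$ has remained the best exponent for
general forces, and the true threshold has remained open. Better results are available under
extra structure: for autonomous forces in one dimension \cite{BD,H}, and for relativistic
particles in a field solving Maxwell's equations in vacuum \cite{JM}. For a related threshold
problem concerning random H\"older velocity fields see \cite{CHR}.

\medskip

We approach the question from the regularity side. Crippa and De Lellis \cite{CDL}, after
\cite{ALM}, showed that the flow of a $W^{1,p}$ field, $p>1$, satisfies the Lusin--Lipschitz
estimate
\begin{equation}\label{LL}
|Z_t(z)-Z_t(z')|\le e^{g(z)+g(z')}|z-z'|
\end{equation}
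with $g\in L^p$. Bru\'e and Nguyen \cite{BN} proved that \eqref{LL} implies the propagation of
\emph{log-Sobolev functionals}, which in phase space read
\[
\mathcal N_q(f):=\int_{B_{1/3}}\int_{\R^{2d}}
\frac{|f(z+h)-f(z)|^2}{|h|^{2d}\log(1/|h|)^{1-q}}\di z\di h ,
\]
and that the resulting estimate is sharp. We show that this mechanism works for \eqref{L} with
half a derivative, and that nothing can work with less.

\begin{theorem}\label{main}
Let $d\ge1$, $1<p\le\infty$, $0<s<1$, and set $s_p:=\max\{1/2,1/p\}$.

Suppose that $s>s_p$, and let $F\in L^p([0,1];W^{s,p}(\R^d))$ be bounded and compactly
supported. Then \eqref{ODE} has a unique regular Lagrangian flow, and \eqref{L} has exactly one
bounded solution for each $f_0\in L^\infty$. If $f_0\in BV\cap L^\infty$ has compact support,
then $\sup_t\mathcal N_q(f_t)<\infty$ for every $q<1$.

If instead $s<s_p$, there is a continuous, compactly supported force in
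$L^p([0,1];W^{s,p}(\R^d))$ for which \eqref{L} has two distinct bounded nonnegative solutions
with the same initial datum. For $d\ge2$ the force can be taken independent of time.
\end{theorem}

Compared with \cite{CJ}, the first part lowers the exponent, allows arbitrary dependence on
time, and gives uniqueness among all bounded solutions. We do not treat the endpoint $s=s_p$.
As a byproduct we prove that bounded, compactly supported solutions of the Vlasov equation are
Lagrangian for every Riesz force that is locally integrable and more singular than the Coulomb
force (Proposition~\ref{riesz}).

Let us describe the proof. In \cite{CDL,BN} the exponent $g$ in \eqref{LL} is the integral of
the maximal function of $\nabla b$ along a trajectory. We build it instead from the
\emph{signed} integrals of the Littlewood--Paley pieces of $F$. That cancellations along
trajectories can replace derivatives is the idea of \cite{CJ}; see also \cite{CG}. Estimating
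such integrals is dual to a velocity averaging lemma. Averaging gains $1/2$ of a derivative for
free transport \cite{GLPS}, but the classical gain in the presence of a force is only $1/4$
\cite{DL2}, which matches the exponent $3/4$.

The new point is to feed the two-point estimate back into the averaging lemma. We bound the
velocity average by a positive quadratic form, related to the multiplier of Jabin, Lin and
Tadmor \cite{JLT} and to the interaction identities of Planchon and Vega \cite{PV}. Its kernel
integrates to zero along straight relative motions. Hence only the \emph{relative} deflection
of two nearby particles matters, and this is what a Lusin--Lipschitz estimate controls. On the
trajectories where the force acts with regularity $a\le1$, we deduce that it acts with
regularity almost $s+a/p'$. If $sp>1$, finitely many steps reach $a=1$.

For the counterexample we concatenate building blocks at shrinking scales, in the spirit of
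\cite{Dep,ACM,BN}. The blocks are sinusoidal kicks with random phases, as in \cite{Pi}, and
nonuniqueness follows from unmixing, as in \cite{DEIJ}.

\medskip

Section~\ref{sec:reg} proves the first part of Theorem~\ref{main}. Section~\ref{sec:count}
proves the second part and contains the application to the Vlasov equation.

\paragraph{Notation.}
$\leb^n$ is the Lebesgue measure, $B_r$ is the ball of radius $r$ centered at $0$, and
$p'=p/(p-1)$. We use the Sobolev--Slobodeckij spaces $W^{s,p}$, with $W^{s,\infty}=C^s$. In
Section~\ref{sec:reg} and Subsection~\ref{sub:riesz} the letters $\lambda,\mu$ range over
$\{1,2,4,\dots\}$, and $F=\sum_\lambda F_\lambda$ is a Littlewood--Paley decomposition in $x$.
The spectrum of $F_\lambda$ lies in $\{|\xi|\le2\lambda\}$, and also in
$\{|\xi|\ge\lambda/2\}$ if $\lambda\ge2$. We let $\Pi_\lambda$ be the multiplier with symbol
$\pi(|\xi|/\lambda)$, where $\pi\in C_c^\infty((1/4,4))$ equals $1$ on $[1/2,2]$. We write
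$A\lesssim B$ for $A\le CB$.

\section{Regularity result}\label{sec:reg}

Here is a more precise form of the positive part of Theorem~\ref{main}.

\begin{theorem}\label{positive}
Let $1<p\le2$ and $1/p<s<1$, and let $F\in L^p([0,1];W^{s,p}(\R^d))$ be bounded.
\begin{itemize}
\item[(i)] There is a unique regular Lagrangian flow $Z$. Each $Z_t$ preserves $\leb^{2d}$ and
is essentially invertible. For $f_0\in L^\infty$, the only bounded solution of \eqref{L} is
$f_t=f_0\circ Z_t^{-1}$.
\item[(ii)] There is a measurable $g:\R^{2d}\to[0,\infty]$ such that, for all $t$ and all
$z\ne z'$ outside a null set,
\[
e^{-6(1+g(z)+g(z'))}\le\frac{|Z_t(z)-Z_t(z')|}{|z-z'|}\le e^{6(1+g(z)+g(z'))}.
\]
Moreover, with $C$ depending only on $d,p,s$ and $r+\norm F_{L^\infty}$,
\[
\leb^{2d}(\{(x,v):|v|\le r,\ g(x,v)>R\})\le C\norm F_{L^pW^{s,p}}^p\,R^{-1}
\qquad\forall R\ge1 .
\]
\item[(iii)] If $f_0\in BV\cap L^\infty$ has compact support, then
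\[
\sup_t\sup_{h\in B_{1/3}}\log(1/|h|)\,\norm{f_t(\cdot+h)-f_t}_{L^2}^2<\infty ,
\]
and therefore $\sup_t\mathcal N_q(f_t)<\infty$ for $q<1$.
\end{itemize}
\end{theorem}

\begin{remark}
If $p>2$ and $s>1/2$, a compactly supported $F\in L^pW^{s,p}$ belongs to $L^2H^{s'}$ for every
$s'\in(1/2,s)$. So Theorem~\ref{positive} contains the first part of Theorem~\ref{main}. Any
other bounded time interval is reduced to $[0,1]$ by scaling.
\end{remark}

In the next two subsections we assume only that $F$ is bounded and that
\begin{equation}\label{besov}
\norm{F_\lambda}_{L^p([0,1]\times\R^d)}\le M\lambda^{-s}\qquad\forall\lambda,
\end{equation}
for some $1<p\le2$ and $s>0$. In Theorem~\ref{positive} this holds with
$M\lesssim\norm F_{L^pW^{s,p}}$.

\subsection{Regularity of Lagrangian flows}

To obtain uniqueness among all solutions we work with measures on curves
$\gamma=(x_t,v_t)\in C([0,1];\R^{2d})$.

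\begin{definition}
Let $V\ge1$. A finite Borel measure $\eta$ on curves is \emph{admissible} if it is concentrated
on solutions of \eqref{ODE} with $\sup_t|v_t|\le V$, and if $(\gamma_t)_\#\eta\le\leb^{2d}$
for every $t$.
\end{definition}

Implicit constants may depend on $d$, $V$ and the exponents, but not on $\eta$ or $F$. Since
$(x_t)_\#\eta\lesssim\leb^d$, for every interval $I\subset[0,1]$ and $1\le q\le2$ we have
\begin{equation}\label{trivial}
\Big\lVert\int_I|\phi(t,x_t)|\di t\Big\rVert_{L^q(\eta)}
\lesssim|I|^{1-1/q}\norm\phi_{L^q(I\times\R^d)} .
\end{equation}
We call a solution of \eqref{ODE} \emph{regular} if $F(t,x_t)=\sum_\lambda F_\lambda(t,x_t)$ in
$L^1(0,1)$. By \eqref{besov} and \eqref{trivial}, $\eta$-a.e.\ curve is regular.

For a function $\phi(t,x)$ and an interval $J$, set
\[
\osc_J(\phi;\gamma):=\sup_{J'\subset J}\Big|\int_{J'}\phi(t,x_t)\di t\Big|,\qquad
[\phi](\gamma):=\sup_{\{J_k\}}\Big(\sum_k\Big|\int_{J_k}\phi(t,x_t)\di t\Big|^2\Big)^{1/2}.
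\]
Here $J'$ is an interval, and $\{J_k\}$ is a finite family of non-overlapping subintervals of
$[0,1]$. Summing over multi-indices $\alpha\in\mathbb N_0^d$, define
\[
G_\lambda(\gamma,J):=\sum_\alpha\frac{(2/\lambda)^{|\alpha|}}{\alpha!}
\osc_J(\partial^\alpha F_\lambda;\gamma),\qquad
G_\lambda(\gamma):=\sum_\alpha\frac{(2/\lambda)^{|\alpha|}}{\alpha!}
[\partial^\alpha F_\lambda](\gamma),
\]
and
\[
g_a(\gamma):=\sum_\lambda\lambda^aG_\lambda(\gamma).
\]
For non-overlapping intervals, Minkowski's inequality gives
\begin{equation}\label{square}
\Big(\sum_kG_\lambda(\gamma,J_k)^2\Big)^{1/2}\le G_\lambda(\gamma).
\end{equation}
We shall use Bernstein's inequality
$\norm{\partial^\alpha F_\lambda(t)}_{L^q}\le(2\lambda)^{|\alpha|}\norm{F_\lambda(t)}_{L^q}$,
valid for $1\le q\le\infty$.

Given two curves $\gamma,\gamma'$, we always write $h_t=x_t-x'_t$ and $w_t=v_t-v'_t$, so that
$\dot h=w$. The next lemma takes the place of the maximal function inequality used in
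\cite{CDL,BN}.

\begin{lemma}\label{twopoint}
Let $\gamma,\gamma'$ be regular, and let $J$ be an interval with $\sup_J|h|\le\delta$ and
$\int_J|w|\di t\le\delta$. Then
\[
\sup_{t_0,t_1\in J}|w_{t_1}-w_{t_0}|\le
\sum_\lambda\min\{1,\lambda\delta\}\big(G_\lambda(\gamma,J)+G_\lambda(\gamma',J)\big).
\]
\end{lemma}

\begin{proof}
We have
$w_{t_1}-w_{t_0}=\sum_\lambda\int_{t_0}^{t_1}(F_\lambda(t,x_t)-F_\lambda(t,x_t'))\di t$. If
$\lambda\delta>1$, we bound the two integrals separately by the terms with $\alpha=0$. If
$\lambda\delta\le1$, we expand
\[
F_\lambda(t,x'_t)-F_\lambda(t,x_t)=\sum_{\alpha\neq0}\frac{(-h_t)^\alpha}{\alpha!}
\partial^\alpha F_\lambda(t,x_t).
\]
The series converges uniformly in $t$ by Bernstein's inequality. On $J$, the function
$h_t^\alpha$ is bounded by $\delta^{|\alpha|}$ and has total variation at most
$|\alpha|\delta^{|\alpha|}$. An integration by parts in time gives
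\[
\Big|\int_{t_0}^{t_1}h_t^\alpha\,\partial^\alpha F_\lambda(t,x_t)\di t\Big|
\le(1+|\alpha|)\delta^{|\alpha|}\osc_J(\partial^\alpha F_\lambda;\gamma).
\]
Finally,
$(1+|\alpha|)\delta^{|\alpha|}\le(2\delta)^{|\alpha|}\le\lambda\delta\,(2/\lambda)^{|\alpha|}$
for $\alpha\ne0$.
\end{proof}

We call a curve \emph{good} if it is regular and $g_1(\gamma)<\infty$.

\begin{proposition}\label{lusin}
Let $\gamma,\gamma'$ be good and set $\Lambda:=1+g_1(\gamma)+g_1(\gamma')$. Then
\[
|\gamma_t-\gamma'_t|\le e^{6\Lambda}|\gamma_{t'}-\gamma'_{t'}|\qquad\forall t,t'\in[0,1].
\]
In particular, two good curves that meet coincide.
\end{proposition}

\begin{proof}
Set $n_t:=|w_t|+\Lambda|h_t|$. Let $J$ be an interval of length at most $1/(2\Lambda)$, let
$t_0\in J$, and put $W:=\sup_J|w|$. Lemma~\ref{twopoint} with
$\delta=|h_{t_0}|+W/(2\Lambda)$ gives $W\le|w_{t_0}|+\Lambda\delta=n_{t_0}+W/2$. Hence
$W\le2n_{t_0}$, and $n_t\le W+\Lambda\delta\le4n_{t_0}$ on $J$. At most $3\Lambda$ such
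intervals join $t'$ to $t$, and $2\Lambda\cdot4^{3\Lambda}\le e^{6\Lambda}$.
\end{proof}

\subsection{The key lemma}

It remains to show that almost every curve is good. The main step is an averaging lemma on the
sublevel sets of $g_a$.

\begin{proposition}\label{key}
Let $\eta$ be admissible, $0\le a\le1$ and $R\ge1$. Let $\theta\in L^2(\eta)$ be real and
vanish outside $\{g_a\le R\}$, and let $\rho_t$ be the density of $(x_t)_\#(\theta\eta)$. Then
\begin{equation}\label{avg}
\int_0^1\norm{\Pi_\lambda\rho_t}_{L^2}^2\di t\lesssim
R\lambda^{-a}\log(2\lambda)\,\norm\theta_{L^2(\eta)}^2\qquad\forall\lambda .
\end{equation}
\end{proposition}

\begin{proof}
Let $f_t$ be the density of $(\gamma_t)_\#(\theta\eta)$. It vanishes for $|v|>V$, and
$\norm{f_t}_{L^2}\le\norm\theta_{L^2}$ by the Cauchy--Schwarz inequality. Write
$\theta'=\theta(\gamma')$. The bound on the marginals and Schur's test give, for any kernel
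$Q(h,w)$, any $t$, and any $\theta_1,\theta_2\in L^2(\eta)$,
\begin{equation}\label{schur}
\iint|\theta_1(\gamma)\theta_2(\gamma')Q(h_t,w_t)|\di\eta\di\eta
\le\norm Q_{L^1}\norm{\theta_1}_{L^2}\norm{\theta_2}_{L^2}.
\end{equation}

\emph{Step 1: a positive quadratic form.}
Fix an even $k\in C_c^\infty(B_{1/4})$ with $k\ge0$ and $\int k=1$. Then $\hat k\ge\cos1$ on
$B_4$. Set $k_\lambda:=\lambda^dk(\lambda\,\cdot)$, $K_\lambda:=k_\lambda*k_\lambda$ and
\[
P(h,w):=-|w|^{-d-1}(w\cdot\nabla)^2K_\lambda(h).
\]
This kernel is integrable on $\{|w|\le2V\}$. Fix $t$ and put $u:=(\nabla k_\lambda)*_xf_t$.
Using polar coordinates for $w=v-v'$, we find
\begin{align*}
\iint\theta\theta'P(h_t,w_t)\di\eta\di\eta
&=\int\!\!\iint\frac{(u(y,v)\cdot w)(u(y,v')\cdot w)}{|w|^{d+1}}\di v\di v'\di y\\
&=\frac12\int\!\!\int_{S^{d-1}}\int_{\omega^\perp}
\Big(\int_\R u(y,v^\perp+r\omega)\cdot\omega\di r\Big)^2\di v^\perp\di\omega\di y .
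\end{align*}
Only $|v^\perp|\le V$ contributes. By the Cauchy--Schwarz inequality in $v^\perp$, the last
expression is bounded below by a multiple of
$\iint|\omega\cdot\nabla k_\lambda*\rho_t|^2\di\omega\di y$. Hence
\begin{equation}\label{pos}
\lambda^2\norm{\Pi_\lambda\rho_t}_{L^2}^2\lesssim\norm{\nabla k_\lambda*\rho_t}_{L^2}^2
\lesssim\iint\theta\theta'P(h_t,w_t)\di\eta\di\eta .
\end{equation}

Choose a smooth partition of unity $1=\psi_0(\lambda w)+\sum_r\psi(w/r)$ on $\{|w|\le2V\}$.
Here $\psi_0$ is supported in $\{|w|\le1\}$, $\psi$ is supported in $\{1/2\le|w|\le2\}$, and
$r=2^j/\lambda\le4V$ with $j\ge0$. There are $O(\log2\lambda)$ values of $r$. Since
$\norm{\psi_0(\lambda w)P}_{L^1}\lesssim\lambda$, the first piece contributes
$O(\lambda\norm\theta_{L^2}^2)$ to \eqref{pos}. The other pieces are derivatives along free
motion:
\[
\psi(w/r)P=w\cdot\nabla_hQ_r,\qquad
Q_r(h,w):=-\psi(w/r)|w|^{-d-1}\,w\cdot\nabla K_\lambda(h).
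\]
The function $Q_r$ is supported in $\mathcal B:=\{|h|\le4/\lambda,\ |w|\le3r\}$, in fact in the
smaller box $\mathcal B_0:=\{|h|\le1/\lambda,\ |w|\le2r\}$, and
\begin{equation}\label{Qbounds}
|\nabla_h^i\nabla_w^jQ_r|\lesssim\lambda^{d+1+i}r^{-d-j}\qquad(i,j\in\{0,1\}).
\end{equation}

\emph{Step 2: one pair of curves.}
Fix $r$, and divide $[0,1]$ into $\lambda r$ intervals $J=[t_0,t_1]$ of length
$1/(\lambda r)$. Define
\begin{align*}
e_J&:=\int_Jw_t\cdot\nabla_hQ_r(h_t,w_t)\di t-Q_r(h_{t_1},w_{t_1})+Q_r(h_{t_0},w_{t_0}),\\
N_J&:=\mathbf1_{\mathcal B}(h_{t_0},w_{t_0})+\mathbf1_{\mathcal B}(h_{t_1},w_{t_1})
+\frac1{|J|}\int_J\mathbf1_{\mathcal B}(h_t,w_t)\di t,\\
D_J(\gamma)&:=\sum_\mu\min\{1,\mu/\lambda\}\,G_\mu(\gamma,J).
\end{align*}
We claim that, for regular curves and with $D:=D_J(\gamma)+D_J(\gamma')$,
\begin{equation}\label{eJ}
|e_J|\lesssim\lambda^{d+1}r^{-d-1}\,D\,N_J .
\end{equation}
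By \eqref{Qbounds} we always have $|e_J|\lesssim\lambda^{d+1}r^{-d}N_J$. This proves the claim
when $4D\ge r$.

Suppose that $4D<r$. We may assume that $(h_{t_*},w_{t_*})\in\mathcal B_0$ for some $t_*\in J$,
since otherwise $e_J=0$. Let $J_*$ be the largest subinterval of $J$ that contains $t_*$ and on
which $|w_t-w_{t_*}|\le r$. On $J_*$ the pair stays in $\mathcal B$, and
$\int_{J_*}|w|\di t\le3/\lambda$. Lemma~\ref{twopoint} with $\delta=4/\lambda$ shows that $w$
oscillates by at most $4D<r$ on $J_*$. By continuity $J_*=J$, and in particular $N_J\ge1$.
Since $\frac{\di}{\di t}Q_r(h_t,w_{t_0})=w_t\cdot\nabla_hQ_r(h_t,w_{t_0})$, we can write
\[
e_J=\int_Jw_t\cdot\big(\nabla_hQ_r(h_t,w_t)-\nabla_hQ_r(h_t,w_{t_0})\big)\di t
-\big(Q_r(h_{t_1},w_{t_1})-Q_r(h_{t_1},w_{t_0})\big).
\]
Now \eqref{eJ} follows from \eqref{Qbounds}, because $|w_t|\le3r$, $|w_t-w_{t_0}|\le4D$ and
$|J|=1/(\lambda r)$.

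\emph{Step 3: summation.}
We have $\min\{1,\mu/\lambda\}\le(\mu/\lambda)^a$. So \eqref{square} gives
$(\sum_JD_J^2)^{1/2}\le\lambda^{-a}g_a$, which is at most $R\lambda^{-a}$ where $\theta\ne0$.
Since $\leb^{2d}(\mathcal B)\lesssim\lambda^{-d}r^d$, it follows from \eqref{eJ} and
\eqref{schur} that
\[
\sum_J\iint|\theta\theta'e_J|\di\eta\di\eta
\lesssim\frac\lambda r\norm\theta_{L^2}\sum_J\norm{D_J\theta}_{L^2}
\le\frac\lambda r(\lambda r)^{1/2}R\lambda^{-a}\norm\theta_{L^2}^2 .
\]
The boundary terms in $\sum_Je_J$ telescope. The two that remain, at $t=0$ and $t=1$,
contribute $O(\lambda\norm\theta_{L^2}^2)$, because $\norm{Q_r}_{L^1}\lesssim\lambda$. We sum
over the dyadic values $r\ge1/\lambda$ and obtain
\[
\int_0^1\iint\theta\theta'P(h_t,w_t)\di\eta\di\eta\di t
\lesssim\big(\lambda\log(2\lambda)+R\lambda^{2-a}\big)\norm\theta_{L^2}^2 .
\]
Together with \eqref{pos} this proves \eqref{avg}.
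\end{proof}

Read backwards, the proposition improves the exponent $a$.

\begin{lemma}\label{improve}
Assume \eqref{besov}, and let $\eta$ be admissible and $R\ge1$. Then
$\eta(\{g_0>R\})\lesssim M^p/R$. If $0\le a\le1$ and $a'<s+a/p'$, then
\[
\eta(\{g_a\le R,\ g_{a'}>R\})\lesssim M^p/R .
\]
\end{lemma}

\begin{proof}
We have $[\phi]\le\int_0^1|\phi(t,x_t)|\di t$. So \eqref{trivial} and Bernstein's inequality
give $\norm{G_\lambda}_{L^p(\eta)}\lesssim M\lambda^{-s}$. Hence
$\norm{g_0}_{L^p(\eta)}\lesssim M$, which implies the first claim.

Set $E:=\{g_a\le R\}$ and $\varepsilon_\lambda:=R\lambda^{-a}\log(2\lambda)$. For an interval
$I$, consider the linear operator
\[
\phi\mapsto\int_I(\Pi_\lambda\phi)(t,x_t)\di t .
\]
By duality and Proposition~\ref{key}, it maps $L^2(I\times\R^d)$ to $L^2(E,\eta)$ with norm
$O(\varepsilon_\lambda^{1/2})$. By \eqref{trivial} it maps $L^1$ to $L^1$ with norm $O(1)$.
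Interpolating, and using \eqref{trivial} once more, we get for $\phi=\Pi_\lambda\phi$
\begin{equation}\label{interval}
\Big\lVert\int_I\phi(t,x_t)\di t\Big\rVert_{L^p(E,\eta)}
\lesssim\min\{\varepsilon_\lambda,|I|\}^{1/p'}\norm\phi_{L^p(I\times\R^d)} .
\end{equation}

We now use the Rademacher--Menshov argument. Let $\mathcal D_j$ be the family of dyadic
subintervals of $[0,1]$ of length $2^{-j}$. Up to a null set, every interval is a disjoint union
of dyadic intervals, at most two from each $\mathcal D_j$. Since $p\le2$, it follows that
\[
[\phi]\le2\sum_{j\ge0}\Big(\sum_{I\in\mathcal D_j}
\Big|\int_I\phi(t,x_t)\di t\Big|^p\Big)^{1/p}.
\]
In \eqref{interval} we use the first entry of the minimum when $2^j\le\lambda$, and the second
otherwise. This yields
$\norm{[\phi]}_{L^p(E,\eta)}\lesssim\varepsilon_\lambda^{1/p'}\log(2\lambda)\norm\phi_{L^p}$.

Take $\phi=\partial^\alpha F_\lambda$ with $\lambda\ge2$ and sum over $\alpha$, noting that
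$\sum_\alpha4^{|\alpha|}/\alpha!=e^{4d}$. We obtain
\[
\norm{G_\lambda}_{L^p(E,\eta)}\lesssim MR^{1/p'}\lambda^{-s-a/p'}\log^2(2\lambda),
\]
and for $\lambda=1$ this is contained in the first paragraph. Therefore
$\norm{g_{a'}}_{L^p(E,\eta)}\lesssim MR^{1/p'}$. Chebyshev's inequality concludes the proof,
because $p/p'-p=-1$.
\end{proof}

\subsection{Proof of Theorem~\ref{positive}}

We use Ambrosio's superposition principle (see \cite[Theorem 8.2.1]{AGS}) in the following
form. Let $m\ge0$ be a bounded, compactly supported, weakly continuous solution of
$\partial_tm+\dv(\tilde bm)=0$, where $\tilde b$ is a locally bounded Borel field. Then there
is a finite measure $\eta$, concentrated on integral curves of $\tilde b$, such that
$(\gamma_t)_\#\eta=m_t\leb^{2d}$ for all $t$.

\begin{proof}[Proof of Theorem~\ref{positive}]
\emph{Step 1: almost every curve is good.}
Choose an integer $n$ with $1/n<s-1/p$. For $0\le a\le1$ we have $a+1/n<s+a/p'$. Applying
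Lemma~\ref{improve} with $a=0,1/n,\dots,(n-1)/n$, we get for every admissible $\eta$
\begin{equation}\label{tail}
\eta(\{g_1>R\})\lesssim M^p/R\qquad\forall R\ge1 .
\end{equation}
Now normalize and let $V\to\infty$. It follows that every finite measure on solutions of
\eqref{ODE} whose marginals are bounded by a multiple of $\leb^{2d}$ is concentrated on good
curves.

\emph{Step 2: the flow.}
Mollify $F$, transport $\mathbf1_{B_r}$ by the smooth flows, and take a weak-star limit. We
obtain a compactly supported solution $0\le f^r\le1$ of \eqref{L} with $f^r_0=\mathbf1_{B_r}$.
It equals $1$ on the ball of radius $r/3-\norm F_{L^\infty}$ for all $t$. Its superposition
measure is concentrated on good curves.

Hence a.e.\ $z$ is the starting point of a good curve $t\mapsto Z_t(z)$, which is unique by
Proposition~\ref{lusin}. The map $Z$ is measurable, being the inverse of the injective Borel
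map $\gamma\mapsto\gamma_0$ on the set of good curves. Moreover
$(Z_t)_\#(\mathbf1_{B_r}\leb^{2d})=f_t^r\leb^{2d}$. Letting $r\to\infty$, we see that $Z_t$
preserves $\leb^{2d}$. It is injective by Proposition~\ref{lusin}, hence essentially
invertible.

By Step 1, any regular Lagrangian flow consists a.e.\ of good curves, and so coincides with
$Z$. Item (ii) follows from Proposition~\ref{lusin} and \eqref{tail}, with
$g(z):=g_1(Z_\cdot(z))$.

\emph{Step 3: the equation.}
A change of variables shows that $f_0\circ Z_t^{-1}$ solves \eqref{L}. Conversely, let $f$ be a
solution with $|f|\le1$. Put $\ell(z):=\log\sqrt{1+|z|^2}$ and choose $C_1$ with
$|b\cdot\nabla\ell|\le C_1$. Let $\chi:=\chi_0(\ell+C_1t-n)$, where $\chi_0$ is smooth and
nonincreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Then
$\zeta:=-(1+f)(\partial_t\chi+b\cdot\nabla\chi)\ge0$. The function
\[
m_t:=\chi(1+f_t)+\int_0^t\zeta\di t'
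\]
solves the continuity equation with field $\tilde b:=b\,\chi(1+f)/m$, where we set
$\tilde b:=b$ on $\{m=0\}$. On $\{\ell\le n-C_1\}$ we have $m=1+f$ and $\tilde b=b$.

Let $\eta$ be a superposition measure of $m$. Along its curves $\ell$ varies by at most $C_1$.
So the curves that visit $\{\ell\le n-2C_1\}$ solve \eqref{ODE}. By Step 1 almost all of them
are good, and hence are trajectories of $Z$. For a Borel set $A\subset\{\ell\le n-3C_1\}$ this
gives
\[
\int_A(1+f_t)\di z=\int_{Z_t^{-1}(A)}(1+f_0)\di z .
\]
Since $n$ is arbitrary, $f_t=f_0\circ Z_t^{-1}$.

\emph{Step 4: logarithmic regularity.}
We argue as in \cite{BN}; constants may now depend on $F$ and $f_0$. The functions $f_t$ are
supported in a fixed ball. Outside a null set,
\[
|f_0(z)-f_0(z')|\lesssim|z-z'|(\mathsf m(z)+\mathsf m(z')),
\]
where $\mathsf m\in L^{1,\infty}$ is the maximal function of $|Df_0|$. Within a fixed large
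ball, the set $\{g>R\}\cup\{\mathsf m>e^R\}$ has measure $O(1/R)$, and so does its image under
$Z_t$. If neither $z$ nor $z+h$ lies in this image, then (ii) gives
$|f_t(z+h)-f_t(z)|\lesssim e^{13R}|h|$. For small $h$ choose $R=\frac1{26}\log(1/|h|)$. Then
\[
\norm{f_t(\cdot+h)-f_t}_{L^2}^2\lesssim|h|+\frac1{\log(1/|h|)},
\]
which proves (iii).
\end{proof}

\section{Counterexamples and singular interactions}\label{sec:count}

We now prove the second part of Theorem~\ref{main}, in the following form.

\begin{theorem}\label{negative}
Let $1\le p\le\infty$ and $0<s<\max\{1/2,1/p\}$. There are continuous, compactly supported
forces
\begin{itemize}
\item[(i)] $F=-\nabla_xU\in L^p([0,1];W^{s,p}(\R^d))$, for every $d\ge1$,
\item[(ii)] $F\in W^{s,p}(\R^d)$ independent of time, for every $d\ge2$,
\end{itemize}
for which \eqref{L} has a bounded, nonnegative, compactly supported solution with
$\norm{f_1}_{L^2}>\norm{f_0}_{L^2}$. This is not the only bounded nonnegative solution with
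datum $f_0$.
\end{theorem}

The last assertion follows from the others. Indeed, mollifying $F$ and passing to the weak
limit produces a bounded nonnegative solution with $\norm{f_1}_{L^2}\le\norm{f_0}_{L^2}$.

\subsection{The building block}

We consider the one-dimensional system
\begin{equation}\label{1d}
\frac{\di x}{\di y}=u,\qquad\frac{\di u}{\di y}=c\,\Phi(y,x),\qquad c\in[1/4,1].
\end{equation}
The variable $y$ will be the time in (i) and the coordinate $x_2$ in (ii). Fix
$\kappa\in(0,1/10)$ and $\nu\in[3\kappa,1-2\kappa]$. For a large real number $\lambda$, set
\[
N:=\lceil\lambda^\nu\rceil,\quad A:=\lambda^\kappa N^{-1/2},\quad
\sigma:=\frac{A\sqrt N}\lambda=\lambda^{\kappa-1},\quad\tau:=\lambda^{-\kappa/2},\quad
\lambda':=\lambda^{1-\kappa/4}.
\]
Note that $N\sigma\le2\lambda^{-\kappa}$. Fix $\chi\in C_c^\infty((0,1))$ with $\chi\ge0$ and
$\int\chi=1$. The \emph{block of frequency $\lambda$} is
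\[
\Phi(y,x):=A\sum_{j=0}^{N-1}\chi(\lambda y-j)\cos(\lambda x+\omega_j),
\qquad0\le y\le N/\lambda+\tau,
\]
where the phases $\omega_j$ are independent and uniform in $[0,2\pi)$. It consists of $N$ short
kicks followed by a free flight of duration $\tau$.

For two solutions of \eqref{1d} write $h=x-x'$ and $w=u-u'$. We say that they are
\emph{$\lambda$-separated} at a given instant if
\[
|w|\le\lambda^{\kappa-1}\qquad\text{and}\qquad|1-e^{i\lambda h}|\ge\lambda^{-\kappa/8}.
\]

\begin{lemma}\label{block}
Let $\lambda$ be large in terms of $\kappa$. Suppose that two particles are $\lambda$-separated
at $y=0$, with $|u|\le1$. Then they are $\lambda'$-separated at the end of the block with
probability at least $1-C\lambda^{-\kappa/20}$, where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
A subscript $j$ denotes the value at $y=j/\lambda$, and $\norm\cdot_2$ is the $L^2$ norm on the
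probability space. Let $\hat\chi(u):=\int\chi(r)e^{iur}\di r$. This function is $1$-Lipschitz,
and $1/2\le|\hat\chi(u)|\le1$ for $|u|\le1$.

During one kick a particle deviates from free motion by at most $A/\lambda^2$. Therefore
\[
u_{j+1}-u_j=\frac{cA}\lambda\operatorname{Re}\big(e^{i\vartheta_j}\hat\chi(u_j)\big)
+O(A^2/\lambda^2),\qquad\vartheta_j:=\omega_j+\lambda x_j .
\]
Conditionally on the previous phases, $\vartheta_j$ is uniform modulo $2\pi$. So the
$\vartheta_j$ are independent and uniform, and the main terms are martingale differences. Hence
$\norm{u(y)-u_0}_2\lesssim\sigma$ throughout the block, and the same holds for $u'$. It follows
that $\norm{w(y)}_2\lesssim\sigma$ and $\lambda\norm{h_j-h_0}_2\lesssim N\sigma$ for
$j\le N$.

Subtracting the formulas for the two particles gives
\[
w_{j+1}-w_j=\frac{cA}\lambda\operatorname{Re}(m_je^{i\vartheta_j})+O(A^2/\lambda^2),\qquad
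m_j:=\hat\chi(u_j)-e^{-i\lambda h_j}\hat\chi(u_j').
\]
The coefficient $m_j$ depends only on the previous phases, and
$\norm{m_j-m_0}_2\lesssim N\sigma$. By the separation assumption,
$\frac14\lambda^{-\kappa/8}\le|m_0|\le2$. Orthogonality of martingale differences now yields
\[
w_N=w_0+c\sigma|m_0|S+\mathcal E,\qquad
S:=N^{-1/2}\sum_j\cos(\vartheta_j+\arg m_0),\qquad\norm{\mathcal E}_2\lesssim N\sigma^2 .
\]
At the end of the block $w=w_N$ and $h=h_N+\tau w_N$. Since
$\lambda'\tau\sigma=\lambda^{\kappa/4}$, we get
\[
\lambda'h=\lambda'(h_0+\tau w_0)+LS+\mathcal E',\qquad
L:=c|m_0|\lambda^{\kappa/4}\in[1,2\lambda^{\kappa/4}],\qquad
\norm{\mathcal E'}_2\lesssim\lambda^{-3\kappa/4}.
\]

Put $T:=\lambda^{\kappa/20}$, and note that
$(\lambda')^{\kappa-1}\ge\sigma\lambda^{\kappa/8}$. By Chebyshev's inequality, outside an event
of probability $O(\lambda^{-\kappa/10})$ we have
\[
|w_N|\le(\lambda')^{\kappa-1},\qquad|\mathcal E'|\le\lambda^{-\kappa/2},\qquad|S|\le T .
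\]
Suppose that these hold but the pair is not $\lambda'$-separated. Then
$\lambda'(h_0+\tau w_0)+LS$ is within $3\lambda^{-\kappa/10}$ of $2\pi\mathbb Z$. So $S$ lies in
one of $O(LT)$ deterministic intervals of length $6\lambda^{-\kappa/10}/L$. By the
Berry--Esseen theorem, $\mathbb P(S\in I)\lesssim|I|+N^{-1/2}$ for every interval $I$. The
probability of this event is therefore
\[
O(T\lambda^{-\kappa/10}+LTN^{-1/2})=O(\lambda^{-\kappa/20}).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{negative}}

\begin{proof}[Proof of Theorem~\ref{negative}]
\emph{Step 1: the force.}
Take $\lambda_0$ large and $\lambda_n:=\lambda_0^{(1-\kappa/4)^{-n}}$, so that
$\lambda_n'=\lambda_{n-1}$. For $n\ge1$, place an independent block of frequency $\lambda_n$ on
$[y_n,y_{n-1}]$, where $y_n\downarrow0$. Let $\Phi$ be the resulting force, extended by zero.
It is smooth for $y\ne0$. For $\lambda_0$ large enough:
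\begin{itemize}
\item $y_0\le1$;
\item the total change of $u$ along any trajectory is at most
$\sum_nA_nN_n/\lambda_n\le1/2$;
\item the failure probabilities in Lemma~\ref{block} add up to at most $1/2$.
\end{itemize}
The amplitudes satisfy $A_n\le\lambda_n^{-\kappa/2}$, so $\Phi$ is continuous.

On bounded sets of the $(y,x)$ plane, a block has $L^p$ norm $O(A(N/\lambda)^{1/p})$, and its
gradient satisfies the same bound multiplied by $\lambda$. By interpolation, its local norms in
$W^{s,p}_{y,x}$ and in $L^p_yW^{s,p}_x$ are
\[
O\big(\lambda^{s+\kappa-\nu/2-(1-\nu)/p}\big).
\]
Choose $\nu=3\kappa$ if $p\le2$, and $\nu=1-2\kappa$ if $p>2$. In both cases the exponent is
negative for small $\kappa$, so these norms are summable in $n$.

\emph{Step 2: unmixing.}
Let $\varphi\in C_c^\infty(\R^2)$ be nonnegative and equal to $4+x$ on $[-3,3]\times[-1,1]$.
For $y>0$, let $\Theta^c(y)$ be the solution of
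\begin{equation}\label{1dL}
\partial_y\Theta+u\,\partial_x\Theta+c\,\Phi\,\partial_u\Theta=0,\qquad\Theta(y_0)=\varphi .
\end{equation}
Then $\norm{\Theta^c(y)}_{L^2}=\norm\varphi_{L^2}$. Since $\Phi$ is bounded, $\Theta^c(y)$ has
a weak limit $\Theta^c(0)$ as $y\downarrow0$. Continuing by free transport for $y<0$, we obtain
a bounded nonnegative solution of \eqref{1dL} for all $y\in\R$. Its support is compact, locally
uniformly in $y$.

Start two particles at $y=y_n$ from $(x,u)\in[-1,1]\times[-1/2,1/2]$ and from
$(x+\pi/\lambda_n,u)$. They are $\lambda_n$-separated. By Lemma~\ref{block}, with probability at
least $1/2$ they are $\lambda_0$-separated at $y_0$, and then $|h|\ge\lambda_0^{-2}$. At $y_0$
both lie in $[-3,3]\times[-1,1]$. Hence
\[
\Delta_n(c):=\norm{\Theta^c(y_n,\cdot+\pi/\lambda_n,\cdot)-\Theta^c(y_n)}_{L^2}^2
\quad\text{satisfies}\quad\mathbb E\,\Delta_n(c)\ge\lambda_0^{-4}
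\]
for all $n$ and $c$. Also $\Delta_n\le4\norm\varphi_{L^2}^2$. By the reverse Fatou lemma and
Fubini's theorem, we can fix the phases so that $\limsup_n\Delta_n(c)>0$ for all $c$ in a set
$\mathcal C\subset[1/4,1]$ of positive measure.

For $c\in\mathcal C$ the sequence $\Theta^c(y_n)$ cannot converge strongly in $L^2$. Therefore
\begin{equation}\label{loss}
\norm{\Theta^c(0)}_{L^2}<\norm\varphi_{L^2}\qquad\forall c\in\mathcal C,
\end{equation}
while the non-strict inequality holds for every $c$.

\emph{Step 3: conclusion.}
For (i) with $d=1$, fix $c\in\mathcal C$ and take $F=c\Phi(t,x)$ and $f_t=\Theta^c(t)$.

For (ii) with $d=2$, take $F(x)=(\Phi(x_2,x_1),0)$. Choose a nonzero
$\psi\in C_c^\infty((-1,0))$ with $\psi\ge0$, and set
\[
f_t(x,v):=\Theta^{c}(x_2,x_1,v_1/v_2)\,\psi(x_2-v_2t)\,\mathbf1_{[1,2]}(v_2),
\qquad c=v_2^{-2}.
\]
By \eqref{1dL} this solves \eqref{L}. It is supported in $\{x_2<0\}$ at $t=0$ and in
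$\{x_2>0\}$ at $t=1$. Thus
\[
\norm{f_1}_{L^2}^2-\norm{f_0}_{L^2}^2=\norm\psi_{L^2}^2\int_1^2v_2
\big(\norm\varphi_{L^2}^2-\norm{\Theta^c(0)}_{L^2}^2\big)\di v_2>0
\]
by \eqref{loss}.

In higher dimensions, multiply $f$ by a nonzero, nonnegative, smooth and compactly supported
solution of free transport in the remaining variables. Finally, multiply $F$ by a smooth cutoff
equal to $1$ near the spatial support of $f$. In case (i), apply the cutoff to the potential
instead. The potential is obtained by replacing each $\cos$ with $-\lambda^{-1}\sin$, and the
extra term obeys the bounds of Step 1.
\end{proof}

\subsection{Singular interactions}\label{sub:riesz}

We end with a nonlinear consequence of the key lemma. Consider the Vlasov equation, that is,
\eqref{L} coupled with
\begin{equation}\label{vlasov}
F=H*\rho,\qquad\rho=\int f\di v,\qquad H(x)=\pm\frac x{|x|^{d+1-\beta}} .
\end{equation}
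The Coulomb force corresponds to $\beta=1$; the Lagrangian structure of its solutions is studied
in \cite{ACF}. The kernel $H$ is locally integrable exactly when $\beta>0$. For bounded $\rho$,
the convolution gives the force only $\beta$ derivatives. The equation supplies the missing
ones.

\begin{proposition}\label{riesz}
Let $0<\beta<1$, and let $f\ge0$ be a bounded solution of \eqref{L}, \eqref{vlasov} with compact
support in $[0,1]\times\R^{2d}$. Then $\rho\in L^2_tH^\sigma_x$ for every $\sigma<1/2$, and $f$
is transported by a measure-preserving flow. In particular all its $L^q$ norms are conserved.
If $f_0\in BV$, then $\sup_t\mathcal N_q(f_t)<\infty$ for $q<1$.
\end{proposition}

\begin{proof}
Multiply $H$ by a smooth cutoff equal to $1$ on a large ball. This does not change $F$ on the
support of $f$. Now $F$ is bounded and $|\hat H(\xi)|\lesssim(1+|\xi|)^{-\beta}$, so
\eqref{besov} holds with $p=2$ and $s=\beta$. A superposition measure $\eta$ of
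$f/\norm f_{L^\infty}$ is admissible. Constants may now depend on $f$.

Suppose that, for some $a\in[0,1]$,
\begin{equation}\label{hyp}
\eta(\{g_a>R\})\lesssim1/R\qquad\forall R\ge1 .
\end{equation}
Fix $\lambda$. Split the curves into the sets $\{g_a\le1\}$, $\{R/2<g_a\le R\}$ for dyadic
$2\le R\le\lambda$, and $\{g_a>\lambda\}$. For all but the last set, apply
Proposition~\ref{key} with $\theta$ equal to the indicator function, for which
$R\norm\theta_{L^2}^2\lesssim1$. The last set contributes to $\rho$ a term whose squared $L^2$
norm is $O(1/\lambda)$. Hence
\[
\norm{\Pi_\lambda\rho}_{L^2([0,1]\times\R^d)}\lesssim\lambda^{-a/2}\log^2(2\lambda).
\]
So \eqref{besov} holds with $p=2$ and any $s<\beta+a/2$. By Lemma~\ref{improve}, \eqref{hyp}
then holds with $a$ replaced by any $a'<a+\beta$.

The bound \eqref{hyp} is true for $a=0$, again by Lemma~\ref{improve}. After finitely many
steps it is true for $a=1$. This gives the regularity of $\rho$, and shows that
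$F\in L^2H^s$ for some $s\in(1/2,1)$. Theorem~\ref{positive} gives the rest.
\end{proof}

Two borderline cases are not covered by our arguments. The iteration in Lemma~\ref{improve}
loses logarithms, and the time-independent force in Theorem~\ref{negative}(ii) is not a
gradient.

\begin{openquestion}
Is \eqref{L} well posed for bounded forces in $L^2_tH^{1/2}_x$? Can uniqueness fail for
$F=-\nabla U$ with $U\in C^{1+s}(\R^d)$ independent of time, $d\ge2$, and $s$ arbitrarily close
to $1/2$?
\end{openquestion}

\end{document}
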